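\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypotheses}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{$C^\infty$-theory for degenerate wave systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Cauchy problem for $\partial_t^2u+Pu=f$, where $P$ is a formally self-adjoint second order system on $\R^d$ whose smooth coefficients may degenerate in an arbitrary way. Combining a commutator estimate with a factorization of Fej\'er--Riesz type, we prove that this problem is well posed in $H^\infty$ if and only if $P\geq -C\log^2(e^2-\Delta)$, and we determine the exact loss of derivatives. For time-dependent coefficients, we extend Oleinik's theorem to systems of any size in any dimension. We also prove finite speed of propagation and characterize well-posedness in Gevrey classes.
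\end{abstract}
\maketitle

\section{Introduction}

Systems of the form
\begin{equation}\label{eq.model}
\partial_t^2u-\sum_{j,k=1}^d\partial_j(A_{jk}\partial_ku)=f,
\end{equation}
with matrix coefficients $A_{jk}$ and a nonnegative stored energy, describe waves in media whose stiffness may vanish. An example is an elastic body whose shear modulus drops to zero. If the coefficients do not depend on time, the spectral theorem provides solutions of finite energy. However, the characteristic roots have variable multiplicity and the energy does not control all first derivatives, so it is not clear that smooth data produce smooth solutions.

The scalar case was settled in 1970 by Oleinik \cite{ol}; see also \cite{ga}. She proved $C^\infty$ well-posedness under a one-sided bound on the time derivative of the coefficients and a Levi condition on the first order terms. Some restriction on the time dependence is necessary \cite{cs}. In the scalar case, the equation can be differentiated thanks to Glaeser's inequality $|\nabla a|^2\leq Ca$ for nonnegative functions \cite{gl}. For systems one would need $|A'(x)\zeta|^2\leq C\langle A(x)\zeta,\zeta\rangle$, and this already fails when $A(x)$ is the orthogonal projection onto $(\cos x,\sin x)$.

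Later results for systems rely on additional structure. Nishitani and Spagnolo \cite{ns} extended Glaeser's inequality and applied it to pseudosymmetric systems in one space variable. Ebert \cite{eb} adapted Oleinik's method to $2\times2$ systems, again in one space variable. Coefficients depending only on time are treated in \cite{gr}, and general systems are well posed in Gevrey classes of small index, see \cite{cnr}. The closest work is that of Parenti and Parmeggiani \cite{pp}, who deduce the well-posedness of second order systems from lower bounds, under a strong structural assumption on the principal symbol. To our knowledge, it has remained open whether Oleinik's theorem holds for general systems \eqref{eq.model}, even with time-independent coefficients. Moreover, already for scalar equations, the classical sharp criteria require assumptions on the set of double characteristics \cite{ip,ho77}, or analytic coefficients and one space variable \cite{ni}.

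Here we prove Oleinik's theorem for systems of arbitrary size in arbitrary dimension (Corollaries \ref{c.second} and \ref{c.oleinik}). It follows from a theorem on first order systems with a degenerate symmetrizer (Theorem \ref{t.first}). For time-independent coefficients we obtain a necessary and sufficient condition, with no assumption on the characteristics (Theorem \ref{t.main}): if $P$ is formally self-adjoint and of second order, then the Cauchy problem for $\partial_t^2+P$ is well posed in $H^\infty$ exactly when
\[
(Pu,u)\geq -C\|\log(e^2-\Delta)u\|^2\qquad\text{for all }u\in H^\infty .
\]
The best constant in this bound, modulo bounded terms, determines the loss of derivatives.

The proofs rest on one observation. When a nonnegative system is conjugated with a Sobolev weight, the resulting commutator is not controlled by the energy. It is, however, the sum of a controlled operator and a \emph{self-adjoint} one, and the latter can be made part of the energy.

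Section \ref{s.hyp} contains the hypotheses, two examples and some preliminaries. In Section \ref{s.wp} we decompose the commutator and prove the well-posedness theorems. Section \ref{s.further} deals with the speed of propagation and with Gevrey classes.

\subsection*{Notation}
The inner product and norm of $L^2(\R^d;\C^m)$ are $(\cdot,\cdot)$ and $\|\cdot\|$. We put
\[
\Lambda=(e^2-\Delta)^{1/2},\qquad \ell=\log\Lambda\geq1,\qquad \|u\|_s=\|\Lambda^su\|,
\]
and $H^\infty$ is the intersection of the Sobolev spaces $H^s$. The space $C_b^\infty$ consists of the functions that are bounded with all their derivatives. For operators on $H^\infty$, adjoints are formal adjoints and inequalities are meant in the sense of quadratic forms. We write
\[
\delta G=[\ell,G],\qquad G^{(z)}=\Lambda^zG\Lambda^{-z}\quad(z\in\C).
\]
For $n\geq2$, let $\Pi_n$ be the spectral projection of $\Lambda$ for $[0,2^n]$, let $E_n$ be its range, and let $G_n=\Pi_nG|_{E_n}$. Constants never depend on $n$.

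An operator $G$ on $H^\infty$ has \emph{order} $\mu$ if $\|Gu\|_{s-\mu}\leq C_s\|u\|_s$ for all $s\in\R$. We denote by $\cA^\mu$ the space of those $G$ for which $\delta^jG$ has order $\mu-j$ for $j=0,1,2$, with the corresponding seminorms. A Cauchy problem of order $j$ in time is \emph{well posed} on $[0,T]$ if it has a unique solution in $C^j([0,T];H^\infty)$ for all initial data in $H^\infty$ and all right-hand sides in $C([0,T];H^\infty)$.

\section{Hypotheses, examples and preliminaries}\label{s.hyp}

Time-dependent equations will be written as first order systems
\begin{equation}\label{eq.first}
u'=L(t)u+f,\qquad u(0)=u_0,
\end{equation}
of the following kind.

\begin{hyp}\label{hyp}
Let $T,\kappa>0$ and $\eta\geq0$.
\begin{enumerate}[(a)]
\item $J\in C([0,T];\cA^1)$, both $J+J^*$ and $N$ belong to $C([0,T];\cA^0)$, and $S\in C^1([0,T];\cA^0)$ satisfies $S=S^*\geq0$.
\item One of the following two conditions holds on $[0,T]$:
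\begin{align}
L&=JS+N, & (T+\eta-t)(S'+SN+N^*S)&\leq\kappa S;\label{eq.minus}\\
L&=SJ+N, & (t+\eta)(-S'+NS+SN^*)&\leq\kappa S.\label{eq.plus}
\end{align}
\end{enumerate}
\end{hyp}

\begin{rem}\label{r.fried}
Let $J=\sum_jA_j(t,x)\partial_j+B(t,x)$ with Hermitian $A_j$, and let $S(t,x)\geq0$ be Hermitian, all with entries in $C^1([0,T];C_b^\infty)$. If $\partial_tS\leq CS$, then $L=JS$ satisfies Hypotheses \ref{hyp} with $\eta=1$ and $N=0$. The same holds for $L=SJ$ if $\partial_tS\geq-CS$. For uniformly positive $S$ these are the symmetric hyperbolic systems of Friedrichs. Here nothing is assumed about the kernel of $S$.
\end{rem}

For second order systems, what matters is a lower bound for the operator. The next example shows that this differs from a lower bound for the symbol. It is a version of the counterexamples of H\"ormander \cite{ho79} and Brummelhuis \cite{br} to the Fefferman--Phong inequality for systems.

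\begin{example}\label{ex.bad}
Let $d=m=2$, $b=\sin x_1$ and $P=-\sum\partial_j(A_{jk}\partial_k)$, where
\[
A_{11}=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad
A_{12}=A_{21}=\frac b2\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
A_{22}=\begin{pmatrix}0&0\\0&b^2\end{pmatrix}.
\]
The full Weyl symbol of $P$ is $(\xi_1,b\xi_2)^{\mathsf T}(\xi_1,b\xi_2)\geq0$. Integration by parts gives
\[
(Pu,u)=\|\partial_1u_1+b\,\partial_2u_2\|^2+\Re(b'\partial_2u_2,u_1).
\]
For $u=(\partial_2\phi,-b^{-1}\partial_1\phi)$ with $\phi\in C_c^\infty((0,1)\times\R)$, the first term vanishes and the second equals $-\frac12\|u_1/b\|^2$. Take $\phi=g(\lambda^{1/2}x_1)g(x_2)e^{i\lambda x_2}$, where $0\neq g\in C_c^\infty(1,2)$ and $\lambda$ is large. Then $\|u_2\|\leq C\|u_1\|$, so $(Pu,u)\leq-c\lambda\|u\|^2$, while $\|u\|_1\leq C\lambda\|u\|$. Hence no bound $P\geq-C\Lambda^{2\theta}$ with $\theta<\frac12$ holds.
\end{example}

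\begin{example}\label{ex.good}
Let the block matrix $A=(A_{jk})$ be Hermitian and nonnegative on $(\C^m)^d$, with entries in $C_b^\infty$. Then $P=-\sum\partial_j(A_{jk}\partial_k)\geq0$. This covers linear elasticity with any nonnegative stiffness tensor. In particular, it covers the Lam\'e system with shear and bulk moduli that are nonnegative and have arbitrary zero sets.
\end{example}

We shall use the following facts about the classes $\cA^\mu$.

\begin{prop}\label{p.prelim}
Let $\mu,\mu'\in\R$.
\begin{enumerate}[\rm(a)]
\item $\cA^\mu$ is closed under adjoints, and $\cA^\mu\cA^{\mu'}\subset\cA^{\mu+\mu'}$. The class $\cA^\mu$ contains all Fourier multipliers of order $\mu$ and all pseudodifferential operators with matrix symbols in $S^\mu_{1,0}$. In particular, it contains the differential operators of order $\mu$ with coefficients in $C_b^\infty$.
\item If $G\in\cA^\mu$, then $G^{(z)}-G$ has order $\mu-1$ and $G^{(z)}-G-z\,\delta G$ has order $\mu-2$. For bounded $\Re z$, the corresponding norms are $O(|z|)$ and $O(|z|^2)$.
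\item If $N\in C([0,T];\cA^0)$ and $W'=NW$, $W(0)=I$, then $W$ and $W^{-1}$ belong to $C^1([0,T];\cA^0)$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The map $\delta$ is a derivation, it vanishes on Fourier multipliers, and $\delta(G^*)=-(\delta G)^*$. The gradient of the symbol of $\ell$ is scalar and lies in $S^{-1}_{1,0}$. Hence $\delta$ lowers the order of a pseudodifferential operator by one, by the calculus in \cite[Section 18.1]{ho3}.

(b) Apply Taylor's formula, using $\frac{d}{dz}G^{(z)}=(\delta G)^{(z)}$ and the fact that the imaginary powers of $\Lambda$ are unitary on every $H^s$.

(c) On each $H^s$, $W$ is invertible and continuously differentiable in norm. By Duhamel's formula,
\begin{align*}
\delta W(t)&=W(t)\int_0^tW^{-1}(\delta N)W\,dr,\\
\delta^2W(t)&=W(t)\int_0^tW^{-1}\big((\delta^2N)W+2(\delta N)(\delta W)\big)\,dr,
\end{align*}
and these operators have orders $-1$ and $-2$. For the inverse, use the identity $\delta(W^{-1})=-W^{-1}(\delta W)W^{-1}$.
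\end{proof}

\section{The well-posedness results}\label{s.wp}

We begin with a factorization lemma. It is a form of the operator Fej\'er--Riesz theorem of Rosenblum \cite{ro}, and is closely related to Ando's theorem on the numerical radius \cite{an}. We include a short proof.

\begin{lem}\label{l.factor}
Let $|\cdot|_0$ and $|\cdot|_1$ be inner product norms on a complex vector space $E$. Let $\mathfrak a$ be a Hermitian form on $E$ with $|\mathfrak a(u,u)|\leq2|u|_0|u|_1$. Then there is a sesquilinear form $\mathfrak b$ such that
\[
\mathfrak a(u,u)=2\Re\mathfrak b(u,u),\qquad|\mathfrak b(u,v)|\leq|u|_0|v|_1\qquad(u,v\in E).
\]
\end{lem}

\begin{proof}
We regard sesquilinear forms as linear functionals on the algebraic tensor product $E\otimes\overline E$. Its projective norm is
\[
\pi(z)=\inf\Big\{\frac12\sum_j\big(|u_j|_0^2+|v_j|_1^2\big):z=\sum_ju_j\otimes\overline{v_j}\Big\}.
\]
Applying the same unitary matrix to the families $(u_j)$ and $(v_j)$ changes neither $z$ nor the sum of squares. If one family is linearly dependent, such a transformation makes one of its members zero, and we can drop the corresponding pair. So it suffices to take the infimum over linearly independent families.

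Suppose that $z$ is Hermitian, that is, $\sum u_j\otimes\overline{v_j}=\sum v_j\otimes\overline{u_j}$. Then two such families have the same span, and $v_j=\sum_ks_{jk}u_k$ with a Hermitian matrix $(s_{jk})$. After a further unitary transformation, $v_j=s_ju_j$ with real $s_j$. Hence
\[
\mathfrak a(z)=\sum_js_j\mathfrak a(u_j,u_j)\leq\sum_j\big(|u_j|_0^2+|v_j|_1^2\big).
\]
Thus $\frac12\mathfrak a\leq\pi$ on the real subspace of Hermitian tensors. By the Hahn--Banach theorem, this restriction of $\frac12\mathfrak a$ has a real-linear extension dominated by $\pi$. The extension is the real part of a complex-linear functional $\mathfrak b$ with $|\mathfrak b|\leq\pi$.
\end{proof}

The next lemma replaces Glaeser's inequality. Its starting point, Estimate \eqref{eq.glaeser}, is Glaeser's argument applied to a quadratic form. Double commutator conditions of a similar kind are familiar from self-adjointness criteria, see \cite{rob}.

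\begin{lem}\label{l.comm}
Let $h$ and $w$ be commuting bounded self-adjoint operators on a Hilbert space $E$, with $w$ positive and invertible. Let $G(t)\geq0$, $t\in[0,T]$, be a norm continuous family of bounded operators. Assume that, for some $c,\sigma>0$,
\begin{equation}\label{eq.double}
\big\|w^{-1}e^{sh}[h,[h,G(t)]]e^{-sh}w^{-1}\big\|\leq c\qquad(-\sigma\leq s\leq\sigma,\ 0\leq t\leq T).
\end{equation}
Put $|u|_G^2=(Gu,u)+\|wu\|^2$. Then there are a norm continuous family of self-adjoint operators $Y(t)$ and constants $K,C$, depending only on $c$ and $\sigma$, such that $|(Yu,u)|\leq C|u|_G^2$ and the operators
\[
G_s^\sharp=G+sY+Kw^2\qquad(-\sigma\leq s\leq\sigma)
\]
satisfy
\begin{equation}\label{eq.sharp}
\tfrac12|u|_G^2\leq(G_s^\sharp u,u)\leq C|u|_G^2,\qquad
\big\|w^{-1}(e^{sh}Ge^{-sh}-G_s^\sharp)u\big\|\leq C|u|_G .
\end{equation}
\end{lem}

\begin{proof}
For real $\tau$, the operator $e^{i\tau h}$ is unitary and commutes with $w$. Hence $e^{i\tau h}Ge^{-i\tau h}\geq0$, and Taylor's formula gives
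\[
0\leq(Gu,u)+\tau(i[h,G]u,u)+\tfrac12c\tau^2\|wu\|^2 .
\]
As $\tau$ is arbitrary, it follows that
\begin{equation}\label{eq.glaeser}
|(i[h,G]u,u)|\leq2\sqrt c\,|u|_G\|wu\|.
\end{equation}

Fix $t$, apply Lemma \ref{l.factor} to the form of $i[h,G]$, and write $\mathfrak b(u,v)=(iMu,v)$. We obtain a bounded operator $M$ with
\begin{equation}\label{eq.M}
[h,G]=M-M^*,\qquad\|w^{-1}Mu\|\leq2\sqrt c\,|u|_G .
\end{equation}
In fact, the bound holds with $\sqrt c$ in place of $2\sqrt c$. If $M_0$ is obtained in this way at $t_0$, then $M_0+\frac12[h,G(t)-G(t_0)]$ therefore satisfies \eqref{eq.M} for $t$ near $t_0$, because $G$ is norm continuous and $w$ is invertible. The conditions \eqref{eq.M} are convex in $M$. A partition of unity thus yields a norm continuous family $M(t)$ satisfying them on $[0,T]$.

Set $Y=-(M+M^*)$. Then $[h,G]=Y+2M$ and $|(Yu,u)|\leq4\sqrt c\,|u|_G\|wu\|$. In particular,
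\[
|s(Yu,u)|\leq\tfrac12|u|_G^2+8c\sigma^2\|wu\|^2,
\]
which gives the first part of \eqref{eq.sharp} with $K=1+8c\sigma^2$. By Taylor's formula and \eqref{eq.double},
\[
e^{sh}Ge^{-sh}-G_s^\sharp=2sM+R-Kw^2,\qquad\|w^{-1}Rw^{-1}\|\leq\tfrac12c\sigma^2 .
\]
Together with \eqref{eq.M}, this gives the second part.
\end{proof}

If $0\leq G\in C([0,T];\cA^\mu)$, then Lemma \ref{l.comm} applies to $G_n$ on $E_n$, with $h=\ell$, $w=\Lambda^{\mu/2-1}$ and any $\sigma$. The constant $c$ does not depend on $n$, since $[\ell,[\ell,G_n]]=(\delta^2G)_n$.

\begin{thm}\label{t.first}
Under Hypotheses \ref{hyp}, Problem \eqref{eq.first} is well posed on $[0,T]$. For every $s\in\R$, its solution satisfies
\begin{equation}\label{eq.est1}
\|u(t)\|_{s-\nu}\leq C_s\Big(\|u_0\|_s+\int_0^t\|f(r)\|_s\,dr\Big),
\end{equation}
where $\nu=1$ if $\eta>0$ and $\nu=2+\lfloor\kappa/2\rfloor$ if $\eta=0$. The constant depends only on $s,T,\eta,\kappa$ and on bounds for the operators in Hypotheses \ref{hyp}{\rm(a)}.
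\end{thm}

\begin{proof}
\emph{Step 1: reduction to $N=0$.} Let $W$ be as in Proposition \ref{p.prelim}(c) and substitute $u=W\tilde u$. In case \eqref{eq.minus}, the new generator is $\tilde J\tilde S$, where
\[
\tilde J=W^{-1}J(W^{-1})^*,\qquad\tilde S=W^*SW,\qquad\tilde S'=W^*(S'+SN+N^*S)W.
\]
In case \eqref{eq.plus}, it is $\tilde S\tilde J$, where $\tilde J=W^*JW$ and
\[
\tilde S=W^{-1}S(W^{-1})^*,\qquad-\tilde S'=W^{-1}(-S'+NS+SN^*)(W^{-1})^*.
\]
So we may assume that $N=0$, with the same $\kappa$ and $\eta$.

\emph{Step 2: a modified energy.} Assume \eqref{eq.minus} and fix $s\in\R$. Put $\rho(t)=T+\eta-t$ and $G=S-\kappa^{-1}\rho S'$. Then $G\geq0$ and, for $t<T$,
\begin{equation}\label{eq.average}
S(t)=\rho(t)^{-\kappa}\Big(\eta^\kappa S(T)+\kappa\int_t^T\rho(r)^{\kappa-1}G(r)\,dr\Big).
\end{equation}
We apply Lemma \ref{l.comm}, with $h=\ell$ and $w=\Lambda^{-1}$, to the family $G_n$ and to the single operator $S_n(T)$. We then define
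\[
\Sigma(t)=\rho(t)^{-\kappa}\Big(\eta^\kappa S_n(T)_s^\sharp+\kappa\int_t^T\rho(r)^{\kappa-1}G_n(r)_s^\sharp\,dr\Big).
\]
This family is self-adjoint and of class $C^1$ on $[0,T)$, and $(\rho^\kappa\Sigma)'\leq0$. The weights in \eqref{eq.average} are nonnegative and have total mass one. Averaging \eqref{eq.sharp} and using the Cauchy--Schwarz inequality, we therefore find that $R=S_n^{(s)}-\Sigma$ satisfies
\[
\tfrac12|v|_S^2\leq(\Sigma v,v)\leq C|v|_S^2,\qquad\|Rv\|_1\leq C|v|_S\qquad(v\in E_n).
\]
Here $|v|_S^2=(Sv,v)+\|v\|_{-1}^2$. In particular $0\leq\Sigma\leq C$, so $\|\Sigma v\|^2\leq C(\Sigma v,v)$.

Let $u'=J_nS_nu$ in $E_n$ and put $v=\Lambda^su$. Then $v'=J_n^{(s)}(\Sigma v+Rv)$. The operator $J^{(s)}$ has order one, and its symmetric part is bounded by Proposition \ref{p.prelim}(b). Hence $\cE=\rho^\kappa(\Sigma v,v)$ satisfies
\[
\cE'\leq2\rho^\kappa\Re\big(J^{(s)}(\Sigma v+Rv),\Sigma v\big)
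\leq C\rho^\kappa\big(\|\Sigma v\|+\|Rv\|_1\big)\|\Sigma v\|\leq C\cE.
\]
By Gronwall's lemma, the propagator $\Phi_n$ of $J_nS_n$ obeys
\begin{equation}\label{eq.singular}
\|\Phi_n(t,r)g\|_{s-1}\leq C\rho(t)^{-\kappa/2}\|g\|_s\qquad(g\in E_n,\ 0\leq r\leq t<T).
\end{equation}

\emph{Step 3: uniform bounds.} We claim that
\begin{equation}\label{eq.prop}
\|\Phi_n(t,r)g\|_{s-\nu}\leq C_s\|g\|_s\qquad(s\in\R,\ 0\leq r\leq t\leq T).
\end{equation}
For $\eta>0$ this is immediate from \eqref{eq.singular}. For $\eta=0$, we replace $\kappa/2$ in \eqref{eq.singular} by a number $\beta\in(\kappa/2,\lfloor\kappa/2\rfloor+1)$ and use the identity
\[
\Phi_n(t,r)=I+\int_r^tJ_n(\tau)S_n(\tau)\Phi_n(\tau,r)\,d\tau .
\]
Each application costs one derivative. It lowers the exponent of $\rho^{-1}$ by one if that exponent exceeds one, and removes the singular factor otherwise. After $\lfloor\kappa/2\rfloor+1$ applications we reach \eqref{eq.prop}.

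In case \eqref{eq.plus}, let $\Phi_n$ be the propagator of $S_nJ_n$. The family $J(T-t)^*S(T-t)$ is of type \eqref{eq.minus}, and its truncated propagator $\check\Phi_n$ satisfies $\Phi_n(t,r)^*=\check\Phi_n(T-r,T-t)$. Since \eqref{eq.prop} holds for $\check\Phi_n$ and all real $s$, it holds for $\Phi_n$ by duality.

\emph{Step 4: passage to the limit.} Let $\hat L_n$ be $J_nS_n\Pi_n$ or $S_nJ_n\Pi_n$, respectively. Its propagator is $\Phi_n\Pi_n+I-\Pi_n$. Thus \eqref{eq.est1} holds for the equations $u'=\hat L_nu+f$, uniformly in $n$. Moreover,
\[
\|(L-\hat L_n)u\|_s\leq C_s2^{-n}\|u\|_{s+2}.
\]
Letting $n\to\infty$, we obtain \eqref{eq.est1} for every solution $u\in C^1([0,T];H^\infty)$ of \eqref{eq.first}. This proves uniqueness.

The solutions of $u_n'=\hat L_nu_n+f$, $u_n(0)=u_0$, are bounded in $C([0,T];H^\infty)$. Hence $u_n'-Lu_n\to f$ in that space. By \eqref{eq.est1}, $(u_n)$ is a Cauchy sequence, and its limit solves \eqref{eq.first}.
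\end{proof}

The loss of one derivative cannot be avoided. Indeed, the system $\partial_tu_1=\partial_xu_2$, $\partial_tu_2=0$ is covered by Remark \ref{r.fried}.

We now turn to the second order problem
\begin{equation}\label{eq.second}
u''+\Gamma u'+Pu+Bu=f,\qquad u(0)=u_0,\quad u'(0)=u_1 .
\end{equation}

\begin{cor}\label{c.second}
Let $0\leq P=P^*\in C^1([0,T];\cA^2)$, $B\in C([0,T];\cA^1)$ and $\Gamma\in C^1([0,T];\cA^1)$, with $\Gamma+\Gamma^*\in C([0,T];\cA^0)$. Put $\tilde B=B-\Gamma'$. Assume that, for some $\alpha,\kappa>0$ and $\eta\geq0$, one of the inequalities
\begin{align}
\rho P'+\alpha\rho^2B^*B&\leq\kappa P, &&\text{where }\rho=T+\eta-t,\label{eq.ominus}\\
-\rho P'+\alpha\rho^2\tilde B\tilde B^*&\leq\kappa P, &&\text{where }\rho=t+\eta,\label{eq.oplus}
\end{align}
holds on $[0,T]$. Then \eqref{eq.second} is well posed, with a finite loss of derivatives that does not depend on the Sobolev index.
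\end{cor}

\begin{proof}
Assume \eqref{eq.ominus} and put $U=(\Lambda u,u')$. The equation is equivalent to $U'=(JS+N)U+(0,f)$, where
\[
J=\begin{pmatrix}0&\Lambda\\-\Lambda&-\Gamma\end{pmatrix},\quad
S=\begin{pmatrix}\Lambda^{-1}P\Lambda^{-1}&0\\0&I\end{pmatrix},\quad
N=\begin{pmatrix}0&0\\-B\Lambda^{-1}&0\end{pmatrix}.
\]
At the vector $(\Lambda p,q)$, the quadratic form of $\rho(S'+SN+N^*S)$ equals
\[
\rho(P'p,p)-2\rho\Re(Bp,q)\leq\kappa(Pp,p)+\alpha^{-1}\|q\|^2 .
\]
So \eqref{eq.minus} holds with the constant $\max\{\kappa,\alpha^{-1}\}$.

Under \eqref{eq.oplus}, put $U=(u,\Lambda^{-1}(u'+\Gamma u))$. The equation now becomes $U'=(SJ+N)U+(0,\Lambda^{-1}f)$, where
\[
J=\begin{pmatrix}-\Gamma&\Lambda\\-\Lambda&0\end{pmatrix},\quad
S=\begin{pmatrix}I&0\\0&\Lambda^{-1}P\Lambda^{-1}\end{pmatrix},\quad
N=\begin{pmatrix}0&0\\-\Lambda^{-1}\tilde B&0\end{pmatrix}.
\]
At $(q,\Lambda p)$, the form of $\rho(-S'+NS+SN^*)$ is $-\rho(P'p,p)-2\rho\Re(q,\tilde B^*p)$, and \eqref{eq.plus} follows in the same way. In both cases Theorem \ref{t.first} applies.
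\end{proof}

For $m=1$, the first alternative in the next result is Oleinik's condition \cite{ol}.

\begin{cor}\label{c.oleinik}
Consider the $m\times m$ system
\[
\partial_t^2u-\sum_{j,k}\partial_j(A_{jk}\partial_ku)+\sum_jB_j\partial_ju+\Gamma\partial_tu+B_0u=f,
\]
with matrix coefficients in $C^1([0,T];C_b^\infty)$, where $A=(A_{jk})$ is Hermitian and nonnegative on $(\C^m)^d$. Assume that, for some $\alpha,c>0$, one of the inequalities
\begin{align*}
\alpha t\,\Big|\sum_jB_j^*\zeta_j\Big|^2&\leq\langle(cA+\partial_tA)\zeta,\zeta\rangle,\\
\alpha(T-t)\Big|\sum_jB_j\zeta_j\Big|^2&\leq\langle(cA-\partial_tA)\zeta,\zeta\rangle
\end{align*}
holds for all $t$, $x$ and $\zeta\in(\C^m)^d$. Then the Cauchy problem is well posed on $[0,T]$.
\end{cor}

\begin{proof}
Put $P=I-\sum\partial_j(A_{jk}\partial_k)$ and $B=\sum B_j\partial_j+B_0-I$. Insert $\zeta=\nabla p$, multiply by $t$ or $T-t$, and integrate over $\R^d$. Since $P\geq I$ absorbs the terms of order zero, we obtain \eqref{eq.oplus} or \eqref{eq.ominus}, respectively, with $\eta=0$ and with $\alpha/2$ in place of $\alpha$.
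\end{proof}

For the rest of this section, $P=P^*\in\cA^2$ is independent of time and need not be bounded below. We consider
\begin{equation}\label{eq.stat}
u''+Pu=f,\qquad u(0)=u_0,\quad u'(0)=u_1 .
\end{equation}
We call $u\in C^2([0,T];H^\infty)$ a \emph{free solution} if it solves \eqref{eq.stat} with $u_1=0$ and $f=0$. The next lemma turns upper bounds for free solutions into lower bounds for $P$. It combines a classical convexity argument, see \cite{le}, with a version of the IMS localization formula.

\begin{lem}\label{l.nec}
Let $T>0$ and let $\psi:[1,\infty)\to[1,\infty)$ be nondecreasing. Assume that, for each $\lambda\geq1$, every $u_0$ in the range of $1_{[0,\lambda]}(\Lambda)$ is the initial value of a free solution with $\|u(T)\|\leq\psi(\lambda)\|u_0\|$. Then
\[
P\geq-T^{-2}\log^2\big(2\psi(2\Lambda)\big)-C .
\]
\end{lem}

\begin{proof}
Let $u$ be a free solution with $\|u_0\|=1$ and $(Pu_0,u_0)=-\beta^2$, where $\beta>0$. Conservation of energy gives $\|u'\|^2+(Pu,u)=-\beta^2$, whence
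\begin{equation}\label{eq.convex}
(\|u\|^2)''=4\|u'\|^2+2\beta^2 .
\end{equation}
Thus $y=\|u\|$ satisfies $y\geq1$, $y'\geq0$ and, since $|y'|\leq\|u'\|$, also $yy''\geq y'^2+\beta^2$. It follows that $(y'^2+\beta^2)/y^2$ is nondecreasing. So $y''\geq\beta^2y$ and $y(T)\geq\cosh\beta T$. With $\varphi(\lambda)=T^{-2}\log^2(2\psi(\lambda))$, we have shown that
\begin{equation}\label{eq.band}
(Pv,v)\geq-\varphi(\lambda)\|v\|^2\qquad\text{whenever }v=1_{[0,\lambda]}(\Lambda)v .
\end{equation}

Now choose a real $\chi\in C_c^\infty(-\log2,0)$ with $\int\chi^2=1$. For $v\in H^\infty$ put $v_r=\chi(\ell-r)v$. Plancherel's theorem in the variable $r$ gives
\[
\int_\R(Pv_r,v_r)\,dr=\frac1{2\pi}\int_\R|\hat\chi(\tau)|^2(P^{(-i\tau)}v,v)\,d\tau .
\]
The function $|\hat\chi|^2/2\pi$ is an even probability density with finite variance. By Proposition \ref{p.prelim}(b), the right-hand side is therefore at most $(Pv,v)+C\|v\|^2$. On the Fourier support of $v_r$ we have $\Lambda\leq e^r\leq2\Lambda$. By \eqref{eq.band}, the left-hand side is at least $-(\varphi(2\Lambda)v,v)$.
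\end{proof}

To state the characterization, we define
\[
\gamma(P)=\inf\{\gamma\geq0:P+\gamma^2\ell^2\text{ is bounded below}\}\in[0,\infty].
\]

\begin{thm}\label{t.main}
For $P=P^*\in\cA^2$, the following are equivalent.
\begin{enumerate}[\rm(a)]
\item For some $T>0$, every $u_0\in H^\infty$ is the initial value of a free solution.
\item Problem \eqref{eq.stat} is well posed on $[0,T]$ for every $T>0$.
\item $P\geq-C\ell^2$ for some $C$, that is, $\gamma(P)<\infty$.
\end{enumerate}
In this case, for $\gamma>\gamma(P)$, $s\in\R$ and $0\leq t\leq T$,
\begin{equation}\label{eq.est2}
\|u(t)\|_{s-\gamma t}\leq C\Big(\|u_0\|_s+\|u_1\|_s+\int_0^t\|f(r)\|_s\,dr\Big).
\end{equation}
If $P$ is bounded below, one may take $\gamma=0$.

Conversely, suppose that all free solutions satisfy $\|u(t)\|\leq C\|u_0\|_\sigma$ for some $t>0$ and $\sigma\geq0$. Then $\sigma\geq\gamma(P)t$. If $\sigma=0$, then $P$ is bounded below.
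\end{thm}

\begin{proof}
Assume (c). Let $\gamma>\gamma(P)$, or let $\gamma=0$ if $P$ is bounded below. We can choose $c,\eps>0$ such that
\[
G:=P+\gamma^2\ell^2+c\geq\eps\gamma^2\ell^2 .
\]
We apply Lemma \ref{l.comm} to $G_n$ with $h=\ell$, $w=I$ and $\sigma=1+|s|+\gamma T$.

Let $z''+P_nz=0$ in $E_n$, with $z(0)=0$ and $z'(0)=g$. As in \cite{cl}, we use a decreasing Sobolev index $s(t)=s-\gamma t$. The function $v=\Lambda^{s(t)}z$ satisfies $\Lambda^{s(t)}z'=v'+\gamma\ell v$ and
\[
v''+2\gamma\ell v'+G_n^{(s(t))}v=cv .
\]
Let $G^\sharp=G_n+s(t)Y+K$ and $\cE=\|v'\|^2+(G^\sharp v,v)$. By Lemma \ref{l.comm},
\[
\cE'=-4\gamma(\ell v',v')-\gamma(Yv,v)+2\Re\big((c+G^\sharp-G_n^{(s(t))})v,v'\big)\leq C\cE .
\]
Moreover, $\cE(0)=\|g\|_s^2$ and $\|v\|^2+\gamma^2\|\ell v\|^2\leq C\cE$. Hence
\[
\|z(t)\|_{s-\gamma t}+\|z'(t)\|_{s-\gamma t}\leq C\|g\|_s .
\]

The same estimate holds for the equation $z''+P_n\Pi_nz=0$ and any $g\in H^\infty$, since $z=tg$ for $g\perp E_n$. Write $z(t)=Z_n(t)g$. The solution of \eqref{eq.stat} with $P_n\Pi_n$ in place of $P$ is
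\[
Z_n'(t)u_0+Z_n(t)u_1+\int_0^tZ_n(t-r)f(r)\,dr,
\]
so it satisfies \eqref{eq.est2} uniformly in $n$. Since $\|(P-P_n\Pi_n)u\|_s\leq C_s2^{-n}\|u\|_{s+3}$, Step 4 of the proof of Theorem \ref{t.first} yields (b) and \eqref{eq.est2}.

Clearly (b) implies (a). Assume (a). The free solutions form a Fr\'echet space, which $u\mapsto u(0)$ maps continuously onto $H^\infty$. By the open mapping theorem, there are $\sigma\geq0$ and $C\geq1$ such that each $u_0$ is the initial value of a free solution with $\|u(T)\|\leq C\|u_0\|_\sigma$. Lemma \ref{l.nec}, with $\psi(\lambda)=C\lambda^\sigma$, gives
\[
P\geq-T^{-2}(\sigma\ell+C')^2-C'.
\]
Thus $\gamma(P)\leq\sigma/T$, and $P$ is bounded below if $\sigma=0$. This proves (c) and, with $T=t$, the converse statements.
\end{proof}

\begin{rem}
By Theorem \ref{t.main}, the systems of Example \ref{ex.good} satisfy \eqref{eq.est2} with $\gamma=0$. The same is true for scalar operators with a nonnegative Weyl symbol in $S^2_{1,0}$, as these are bounded below \cite{fp}. In contrast, the Cauchy problem for Example \ref{ex.bad} is not well posed. So the nonnegativity of $A$ in Corollary \ref{c.oleinik} cannot be replaced by that of the symbol $\sum A_{jk}\xi_j\xi_k$.
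\end{rem}

The logarithm in condition (c) is needed even for scalar differential operators.

\begin{example}
On $\R^2$ let $a=e^{-1/|x_1|}$ and $b=\beta|x_1|^{-q}$, with $\beta,q>0$. Then $a,ab\in C_b^\infty$, and $P=-a^2\partial_2^2-2iab\,\partial_2$ is symmetric. After a Fourier transform in $x_2$, it becomes multiplication by $p=(a\xi_2+b)^2-b^2$.

If $p<-1$, then $2ab|\xi_2|>1$, and so $|x_1|^{-1}\leq(1+\eps)\log|\xi_2|+C_\eps$. Since $p\geq-b^2$, we obtain $P\geq-(1+\eps)\beta^2\ell^{2q}-C_\eps$ for every $\eps>0$.

Conversely, for large $y$, take a bump function $u$ in the variables $(x_1,\xi_2)$ adapted to the rectangle
\[
|x_1^{-1}-y|\leq y^{-1},\qquad|\xi_2+\beta y^qe^y|\leq1 .
\]
There $p=-(1+o(1))\beta^2y^{2q}$. Moreover $\|u\|_1\leq Cy^qe^y\|u\|$, so Jensen's inequality gives $\|\ell u\|\leq(1+o(1))y\|u\|$. Hence $\gamma(P)$ equals $0$, $\beta$ or $\infty$ according as $q<1$, $q=1$ or $q>1$. The Cauchy problem is well posed exactly when $q\leq1$, although $P$ is never bounded below.
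\end{example}

\section{Further properties of the solutions}\label{s.further}

\subsection{Finite speed of propagation}
In this subsection $P$, $B$ and $\Gamma$ are differential operators with coefficients in $C^1([0,T];C_b^\infty)$. Let $c_0$ be the supremum of the moduli of the characteristic roots $\tau(t,x,\xi)$ of \eqref{eq.second} over $|\xi|=1$.

\begin{prop}
Assume the hypotheses of Corollary \ref{c.second}, or condition {\rm(c)} of Theorem \ref{t.main} with $B=\Gamma=0$. Let $c>c_0$, $t_0\leq T$ and
\[
\Omega=\{(t,x):t\geq0,\ |x-x_0|<c(t_0-t)\}.
\]
If $f$ vanishes in $\Omega$ and $u_0,u_1$ vanish on its base, then $u$ vanishes in $\Omega$. Consequently, the Cauchy problem has a unique solution in $C^2([0,T];C^\infty(\R^d;\C^m))$ for all smooth data, with no condition at infinity.
\end{prop}

\begin{proof}
We convolve the coefficients with a Gaussian in $x$ and take Bernstein polynomials in $t$. This gives real analytic approximations in $C^1([0,T];C_b^\infty)$. It preserves the symmetry of $P$ and the order of $\Gamma+\Gamma^*$. Given $\eps>0$, we add $\eps\Lambda^2$ to the approximation of $P$. For a sufficiently close approximation, this term absorbs the errors in all the assumed form inequalities. These therefore hold with constants independent of $\eps$.

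Let $u_\eps$ solve the approximate problem with the same data. Applying the uniform estimates of Section \ref{s.wp} to $u_\eps-u$, we see that $u_\eps\to u$ in $C([0,T];H^\infty)$. For small $\eps$, the hyperboloids
\[
t_0-t=(r^2+c^{-2}|x-x_0|^2)^{1/2},\qquad r>0,
\]
are noncharacteristic for the approximate system, and they sweep out $\Omega$. Holmgren's theorem states that solutions of a linear system with analytic coefficients continue uniquely across noncharacteristic hypersurfaces, see \cite{jo}. Hence $u_\eps=0$ in $\Omega$, and so $u=0$ there.

In the last assertion, existence follows by a locally finite partition of unity, and uniqueness by cutting off the solution outside a given cone.
\end{proof}

\subsection{Gevrey classes}
When condition (c) of Theorem \ref{t.main} fails, the size of the negative part of $P$ determines the admissible Gevrey indices. Fix $\theta\in(0,1)$ and put $\omega=\Lambda^\theta$. The spaces $\cG_r=\{u:e^{r\omega}u\in L^2\}$, $r>0$, make up the Gevrey class of index $1/\theta$.

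\begin{thm}\label{t.gevrey}
Let $P$ be a symmetric, time-independent differential operator of order at most two. Assume that each of its coefficients $a$ satisfies $\|\partial^\alpha a\|_\infty\leq C^{|\alpha|+1}(\alpha!)^{1/\theta}$ for all $\alpha$. Then the following are equivalent.
\begin{enumerate}[\rm(a)]
\item For some $r,T>0$, every $u_0\in\cG_r$ is the initial value of a free solution.
\item For every $r>0$ there are $r',T>0$ such that \eqref{eq.stat}, with $f=0$, has a unique solution in $C^2([0,T];\cG_{r'})$ for all $u_0,u_1\in\cG_r$.
\item $P\geq-C\Lambda^{2\theta}$ for some $C$.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (b) implies (a). If (a) holds, the open mapping theorem allows us to apply Lemma \ref{l.nec} with $\psi(\lambda)=Ce^{r\lambda^\theta}$. This gives (c).

Assume (c). We first show that there is $r_0>0$ such that, for $|r|\leq r_0$,
\begin{equation}\label{eq.gev}
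\|e^{r\omega}Pe^{-r\omega}u\|\leq C\|u\|_2,\qquad
\|e^{r\omega}[\omega,[\omega,P]]e^{-r\omega}u\|\leq C\|u\|_{2\theta}.
\end{equation}
For $j\in\mathbb Z^d$, let $Q_j$ be the Fourier projection onto $j+[0,1)^d$. On operators of the form $Q_jXQ_k$, the commutator with $-i\partial_l$ acts as $j_l-k_l$ plus a map of norm at most one. So, if $|j_l-k_l|\geq2$, each coefficient $a$ satisfies
\[
\|Q_jaQ_k\|\leq(|j_l-k_l|-1)^{-p}\|\partial_l^pa\|_\infty\qquad(p\in\mathbb N).
\]
Optimizing in $p$ and $l$ gives $\|Q_jaQ_k\|\leq Ce^{-2r_0|j-k|^\theta}$ for some $r_0>0$. The symbol of $\omega$ satisfies
\[
|\omega(\xi)-\omega(k)|\leq\min\big\{|\xi-k|^\theta,\ |\xi-k|\Lambda(k)^{\theta-1}\big\}.
\]
On the same blocks, the commutator with $\omega$ therefore has norm at most $C(1+|j-k|)\Lambda(k)^{\theta-1}$, and conjugation by $e^{r\omega}$ has norm at most $Ce^{r_0|j-k|^\theta}$. Summation over $j-k$ proves \eqref{eq.gev}.

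Put $\omega_n=2^{n\theta}$. By (c) and \eqref{eq.gev}, Lemma \ref{l.comm} applies to $G=P_n+C\omega_n^2$ with $h=\omega$, $w=\omega_nI$ and $\sigma=r_0$. It gives
\[
\|(e^{r\omega}P_ne^{-r\omega}-G_r^\sharp)v\|\leq C\omega_n|v|_G .
\]
Let $z''+P_nz=g$ in $E_n$ and $v=e^{r\omega}z$, where $0\leq r\leq r_0$. Gronwall's lemma for $\|v'\|^2+(G_r^\sharp v,v)$ yields
\begin{equation}\label{eq.gevest}
\|v(t)\|\leq C2^ne^{C_0\omega_nt}\Big(\|v(0)\|+\|v'(0)\|+\int_0^t\|e^{r\omega}g(\tau)\|\,d\tau\Big).
\end{equation}

To prove (b), we may assume that $r\leq r_0$. Let $z_n''+P_nz_n=0$, with data $\Pi_nu_0$ and $\Pi_nu_1$. The difference $y_n=z_{n+1}-z_n$ solves
\[
y_n''+P_{n+1}y_n=-(\Pi_{n+1}-\Pi_n)Pz_n,
\]
and its initial data are $O(e^{-r\omega_n})$ in $L^2$. By \eqref{eq.gev} and \eqref{eq.gevest}, the right-hand side is $O(8^ne^{(C_0T-r)\omega_n})$ in $L^2$ on $[0,T]$. We now apply \eqref{eq.gevest} in $E_{n+1}$ with $r=0$. Since $\omega_{n+1}\leq2\omega_n$, we get
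\[
\|y_n(t)\|\leq C16^ne^{(3C_0T-r)\omega_n}.
\]
For $T=r/(6C_0)$ and $r'=r/8$, the series $\sum\Lambda^2y_n$ therefore converges in $C([0,T];\cG_{r'})$. By \eqref{eq.gev} and the equation, $z_n$ converges in $C^2([0,T];\cG_{r'})$ to a solution.

Finally, a solution with zero data satisfies \eqref{eq.convex} with $\beta=0$. Hence $\log\|u\|$ is convex on every interval where $u\neq0$. A convex function is bounded below on a bounded interval, so $u(0)=0$ forces $u\equiv0$.
\end{proof}

If the principal symbol of $P$ is nonnegative, then $P\geq-C\Lambda$ by the sharp G\aa rding inequality for systems \cite[Section 18.1]{ho3}. In this case Theorem \ref{t.gevrey} gives well-posedness for every Gevrey index $1/\theta\leq2$, whatever the size of the system. Example \ref{ex.bad} shows that this range cannot be enlarged, even for analytic coefficients and a nonnegative full symbol.

\end{document}
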